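\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}{Question}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
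\newcommand{\actson}{\curvearrowright}

\title{Higher cocycle superrigidity for Bernoulli actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Popa's cocycle superrigidity theorem, for abelian targets, to cocycles of arbitrary degree. We show that the orbit equivalence relation of a Bernoulli action of $\SL_d(\Z)$ has the same cohomology as the group in every degree $k\leq (d-3)/3$, with coefficients in $\T$, $\R$ or any countable abelian group. Similar statements hold for product groups, cocompact real hyperbolic lattices, mapping class groups and $\Aut(\F_d)$. As an application, we classify the Cartan inclusions which give rise to this relation when $d\geq 9$: there are exactly two.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Feldman and Moore \cite{FM77a,FM77b}, a Cartan subalgebra of a separable II$_1$ factor is encoded by an ergodic probability measure preserving (\emph{p.m.p.}) equivalence relation $\cR$ together with a class in $H^2(\cR,\T)$. To understand the factors arising from a group such as $\SL_d(\Z)$, one must therefore locate their Cartan subalgebras, classify the resulting relations, and compute the cohomology of these relations. The first problem is the subject of \cite{BIP21}, where uniqueness of weakly compact Cartan subalgebras is obtained for all properly proximal groups. The present work is devoted to the third problem.

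Let $\cR$ be the orbit equivalence relation of a Bernoulli action $\Gamma\actson X$. Constant cocycles give a map $H^k(\Gamma,A)\to H^k(\cR,A)$ for every Polish abelian group $A$. In degree one there is a rich theory.
\begin{enumerate}
\item If $\Gamma$ is an infinite group with property (T), or a product of a non-amenable group and an infinite group, then this map is an isomorphism for $A=\T$ and for countable $A$. This is the abelian case of Popa's cocycle superrigidity theorems \cite{Po07,Po08}. See \cite{Fu07,PS12,BTD18,Di22} for further developments.
\item If $\Gamma$ has positive first $\ell^2$-Betti number, the map is not onto for $A=\T$ \cite{PS12}.
\end{enumerate}

Far less is known in higher degrees, although degree two is the one that classifies Cartan inclusions. Popa asked whether $H^k(\cR,\T)=H^k(\Gamma,\T)$ for Bernoulli actions of property (T) groups \cite[Section 6]{Po07}. Jiang showed that this fails in degree two for some of them \cite{Ji16}. Apart from cases where it vanishes for reasons of dimension, as for treeable relations \cite{Ki14}, we know of no earlier computation of $H^2(\cR,\T)$. One difficulty is that the arguments in degree one end with a fixed point theorem, for which there is no substitute in higher degrees. Our first result answers Popa's question for $\SL_d(\Z)$ in a stable range.

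\begin{thm}\label{toy}
Let $k\geq 1$ and $d\geq 3k+3$. Let $\cR$ be the orbit equivalence relation of a non-trivial Bernoulli action of $\Gamma=\SL_d(\Z)$. Let $A$ be $\T$, $\R$ or a countable abelian group. Then the natural map $H^j(\Gamma,A)\to H^j(\cR,A)$ is an isomorphism for all $j\leq k$.
\end{thm}

Together with \cite{FM77b} and Milnor's computation of $K_2(\Z)$, this gives the following.

\begin{cor}\label{two}
For $d\geq 9$ we have $H^2(\cR,\T)=\Z/2\Z$. Up to isomorphism, exactly two Cartan inclusions have $\cR$ as their equivalence relation. They are the inclusions of $L^\infty(X)$ in $L^\infty(X)\rtimes\SL_d(\Z)$ and in the crossed product twisted by the non-trivial class in $H^2(\SL_d(\Z),\T)$.
\end{cor}

\begin{rem}\label{steinberg}
Theorem \ref{toy} also holds for the Steinberg group $\St_d(\Z)$. For $d\geq 9$, its Bernoulli actions thus give relations with property (T) such that $H^1(\cR,A)=H^2(\cR,A)=0$ for all the above groups $A$. Like the hyperfinite relation, such a relation comes from only one Cartan inclusion.
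\end{rem}

The proof combines Popa's malleable deformation with an isoperimetric argument. Resampling a small proportion of the Bernoulli coordinates changes a cocycle by a small cocycle, so the main point is to show that small cocycles are trivial. The set on which such a cocycle takes large values is sparse, and we cut it into finite pieces with small boundary. We then push each piece to infinity, at a cost proportional to its size. This halves the size of the cocycle, and we iterate.

The device which pushes cochains to infinity is a higher dimensional version of the Ponzi schemes that characterize non-amenability \cite{BW92}. We call it a \emph{$k$-Ponzi scheme} (Definition \ref{ponzi}). Say that $\Gamma$ is \emph{$A$-superrigid up to degree $k$} if $H^j(\Gamma,L^0(X,A)/A)=0$ for all $j\leq k$ and all Bernoulli actions $\Gamma\actson X$. This implies the conclusion of Theorem \ref{toy} for $A$.

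\begin{thm}\label{main}
If $\Gamma$ admits a $k$-Ponzi scheme, then it is $A$-superrigid up to degree $k$ for every countable abelian group $A$. If the scheme is strong, the same holds for $A=\T$ and $A=\R$.
\end{thm}

Combining this criterion with a homological stability argument, we obtain the following list.

\begin{thm}\label{list}
The following groups are $A$-superrigid up to degree $k$ when $A$ is $\T$, $\R$ or a countable abelian group:
\begin{enumerate}
\item groups with a normal subgroup $\Gamma_0\times\dots\times\Gamma_k$, where each $\Gamma_i$ contains $\F_2$;
\item cocompact lattices in the isometry group of the real hyperbolic space $\bH^n$, for $n\geq 2k+2$; if $A$ is countable, $n\geq k+2$ suffices;
\item $\SL_d(\Z)$, $\St_d(\Z)$, $\Aut(\F_d)$ and the mapping class group of a genus $d$ surface with one boundary component, for $d\geq 3k+3$.
\end{enumerate}
\end{thm}

We do not claim that these ranges are optimal, and we do not address the uniqueness of Cartan subalgebras. In particular, Corollary \ref{two} counts inclusions rather than factors. The following questions remain.

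\begin{que}
\begin{enumerate}[(a)]
\item Is $\SL_d(\Z)$ superrigid up to degree $d-2$? This is the range in which Bader and Sauer prove vanishing with unitary coefficients \cite{BS23}.
\item Is every lattice in a simple Lie group of rank $r$ superrigid up to degree $r-1$?
\item Is there a version of Corollary \ref{two} for cocycles with non-abelian coefficients?
\end{enumerate}
\end{que}

\subsection{Organization of the paper}
Section 2 fixes the notation and contains two homological lemmas. In Section 3 we decompose sparse random sets. In Section 4 we define Ponzi schemes, construct examples, and prove Theorem \ref{main} and the first two parts of Theorem \ref{list}. Section 5 treats $\SL_d(\Z)$ and the remaining groups.

\subsection{Sources of the ideas}
The use of malleability is due to Popa. In degree one, Lemma \ref{descent} is the untwisting lemma of \cite{Po07,Fu07}. Fr\k{a}czyk proved that sparse factor of i.i.d.\ subsets of exact groups are approximately hyperfinite \cite{Fr25}; see also \cite{CI10,CMP25}. Section 3 gives a direct proof of the weaker form that we need, using a discrete version of F\"ollmer's drift \cite{Le13} and a standard coupling \cite{AS19}. The examples in Section 4 are close in spirit to the swindles of Diana and Nowak on products of trees \cite{DN17}, and to Pansu's use of the geodesic flow in $L^p$-cohomology \cite{Pa08}. Section 5 adapts Quillen's method for homological stability.

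\section{Notation}

\subsection*{Actions and cohomology}
The letter $\Gamma$ denotes a countable group. A \emph{Bernoulli action} is a shift $\Gamma\actson(X_0,\mu_0)^\Gamma$ with standard base; it is \emph{non-trivial} if $\mu_0$ is not a point mass. Finite or countable products of Bernoulli actions, and their restrictions to subgroups, are again Bernoulli actions.

We write $L^0(X,A)$ for the $\Gamma$-module of classes of measurable maps $X\to A$, and set $\cM(X)=\cM(X,A)=L^0(X,A)/A$. For a free action with orbit relation $\cR$ we have $H^j(\cR,A)=H^j(\Gamma,L^0(X,A))$ \cite{FM77a}. By the long exact sequence, if $H^j(\Gamma,\cM(X))=0$ for all $j\leq k$, then $H^j(\Gamma,A)\to H^j(\cR,A)$ is an isomorphism for all $j\leq k$.

The exact sequence $0\to\cM(X,\Z)\to\cM(X,\R)\to\cM(X,\T)\to0$ shows that superrigidity for $\Z$ and $\T$ implies superrigidity for $\R$. So from now on $A$ is either $\T=\R/\Z$ or a countable abelian group. For $a\in A$ we let $|a|$ be the distance to $0$ in the first case, and $|a|=1_{a\neq0}$ in the second.

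The Hochschild--Serre spectral sequence gives the next lemma.

\begin{lem}\label{normal}
Let $\Lambda$ be a normal subgroup of $\Gamma$, and let $\cM$ be a $\Gamma$-module with $H^j(\Lambda,\cM)=0$ for all $j<k$. Then $H^j(\Gamma,\cM)=0$ for all $j<k$, and $H^k(\Gamma,\cM)=H^k(\Lambda,\cM)^{\Gamma/\Lambda}$. In particular, superrigidity up to a given degree passes from $\Lambda$ to $\Gamma$.
\end{lem}

\begin{lem}\label{descent}
Assume that $\Gamma$ is $A$-superrigid up to degree $k-1$, an empty condition if $k=0$. Let $X$ and $U$ be Bernoulli actions. Then the following maps are injective:
\begin{enumerate}[(i)]
\item the pull-back $H^k(\Gamma,\cM(X))\to H^k(\Gamma,\cM(X\times U))$;
\item the difference of the two pull-backs $H^k(\Gamma,\cM(X))\to H^k(\Gamma,\cM(X\times X))$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the complex
\[0\to L^0(X,A)\to L^0(X\times U,A)\to L^0(X\times U^2,A)\to\cdots,\]
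whose differential is the alternating sum of the pull-backs omitting one $U$-coordinate. It is exact: by Fubini's theorem, a primitive of a closed function is obtained by freezing its first $U$-coordinate at a generic point. The subcomplex of constants is exact as well, since its maps are alternately the identity and zero. Hence the quotient complex
\[0\to\cM(X)\to\cM(X\times U)\to\cM(X\times U^2)\to\cdots\]
is exact. Taking $X$ to be a point and renaming $U$, we also get an exact complex $0\to\cM(X)\to\cM(X^2)\to\cM(X^3)\to\cdots$.

Write either complex as $0\to\cM_0\to\cM_1\to\cdots$, and let $\mathcal K_i$ be the image of $\cM_i$ in $\cM_{i+1}$. The exact sequences
\[H^{j-1}(\Gamma,\mathcal K_{i+1})\to H^j(\Gamma,\mathcal K_i)\to H^j(\Gamma,\cM_{i+1})\]
show, by induction on $j$, that $H^j(\Gamma,\mathcal K_i)=0$ for all $i$ and all $j<k$. The kernel of $H^k(\Gamma,\cM_0)\to H^k(\Gamma,\cM_1)$ is a quotient of $H^{k-1}(\Gamma,\mathcal K_1)$, so it is zero.
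\end{proof}

\subsection*{Complexes and random cochains}
A \emph{$\Gamma$-complex} is a contractible CW-complex $\Xi$ whose cells are permuted freely by $\Gamma$, with finitely many orbits. We orient the cells invariantly. We call $\sigma$ a \emph{face} of $\tau$ if the incidence number $[\tau:\sigma]$ is non-zero. We denote by $C^j(\Xi,A)$ the cellular cochains, and by $C^j_c(\Xi,A)$ the finitely supported ones.

Let $\Gamma\actson Y$ be a Bernoulli action. A \emph{random $j$-cochain over $Y$} is a $\Gamma$-equivariant measurable map $c:Y\to C^j(\Xi,A)$. It is \emph{constant} if it does not depend on the point of $Y$. Random cochains form the complex $\Hom_\Gamma(C_*(\Xi),L^0(Y,A))$, which computes $H^*(\Gamma,L^0(Y,A))$. Its quotient by the constant cochains computes $H^*(\Gamma,\cM(Y))$.

For an equivariant random function $f\geq0$ on the cells, we write $\langle f\rangle=\sum_\sigma\E f(\sigma)$, where $\sigma$ runs over orbit representatives. The \emph{density} of an equivariant random set $S$ of cells is $\langle 1_S\rangle$. We put $\|c\|=\langle|c|^2\rangle^{1/2}$. This defines a complete metric on random cochains, for which $d$ is continuous. We use the same notation for real cochains.

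Suppose that $(f^z)_{z\in\Gamma}$ are non-negative random functions on the cells, and that $(z,\sigma)\mapsto f^z(\sigma)$ is equivariant. Invariance of the measure gives the \emph{mass transport principle}
\begin{equation}\label{mtp}
\Big\langle\sum_{z\in\Gamma}f^z\Big\rangle=\E\sum_{\sigma}f^e(\sigma),
\end{equation}
where the last sum is over all cells.

\section{Sparse random sets}

Let $I=\Gamma\times\N$, and let $(\omega_i)_{i\in I}$ be independent uniform signs. We also use uniform variables $(t_i)_{i\in I}$ in $[0,1]$ and standard exponential variables $(\theta_\gamma)_{\gamma\in\Gamma}$, all independent. The group $\Gamma$ acts on these data by translation. A \emph{cylinder} is an event depending on finitely many of the signs $\omega_i$.

\begin{lem}\label{labels}
To each cylinder $W$ with $0<\bP(W)<1$ one can associate a random element $z_W\in\Gamma$, defined on $W$ and taking finitely many values, such that:
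\begin{enumerate}[(i)]
\item the assignment is $\Gamma$-equivariant;
\item if $\bP(W),\bP(W')\leq\eps\leq 1/e$, then
\[\bP\big(W\cap W'\cap\{z_W\neq z_{W'}\}\big)\leq\frac{20\,\eps}{\sqrt{\log(1/\eps)}}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Reveal the signs in the order given by the times $t_i$. For a non-empty cylinder $W$, write $\bP_W$ and $\E_W$ for the law and the expectation conditioned on $W$. On $W$, define
\[v^W_i=\E_W\big[\omega_i\mid t,\ (\omega_j)_{t_j<t_i}\big].\]
This vanishes unless $W$ depends on $\omega_i$, so $v^W$ is a finitely supported vector in $\ell^2(I)$.

If $E\subset W$ are non-empty cylinders, the relative entropy of $\bP_E$ with respect to $\bP_W$ is $\log(\bP(W)/\bP(E))$. The chain rule and Pinsker's inequality, applied for each fixed order, give
\begin{equation}\label{entropy}
\E_E\|v^E-v^W\|_2^2\leq2\log\frac{\bP(W)}{\bP(E)}.
\end{equation}
Comparing $W$ with the whole space, we get in particular $\E_W\|v^W\|_2^2\leq2L_W$, where $L_W=\log(1/\bP(W))$.

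On $W$ we have $\prod_i(1+\omega_iv_i^W)=1/\bP(W)$. Hence $v^W\neq0$ when $\bP(W)<1$, and
\[L_W\leq\sum_i\omega_iv_i^W=\|v^W\|_2^2+\sum_i(\omega_i-v_i^W)v_i^W.\]
Under $\bP_W$, the last sum is a sum of martingale differences, with second moment at most $\E_W\|v^W\|_2^2\leq2L_W$. By Chebyshev's inequality,
\begin{equation}\label{large}
\bP_W\big(\|v^W\|_2^2<L_W/2\big)\leq 8/L_W.
\end{equation}

Define a probability measure on $\Gamma$ by $p_W(\gamma)=\sum_n(v^W_{(\gamma,n)})^2/\|v^W\|_2^2$. Let $z_W$ be the element $\gamma$ which minimizes $\theta_\gamma/p_W(\gamma)$. This is equivariant, and $z_W$ takes finitely many values.

Take $W,W'$ as in (ii), and put $E=W\cap W'$ and $L=\log(1/\eps)$. We may assume $E\neq\emptyset$. Work on $E$, and condition on $\omega$ and $t$. Write $p=p_W$, $p'=p_{W'}$, and $q=\max(p,p')$. We have $z_W=z_{W'}=\gamma$ as soon as $\theta_\gamma/\min(p,p')(\gamma)<\theta_{\gamma'}/q(\gamma')$ for all $\gamma'\neq\gamma$. This has probability at least $\min(p,p')(\gamma)/\|q\|_1$. Summing over $\gamma$, we see that $z_W\neq z_{W'}$ with conditional probability at most
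\[\|p-p'\|_1\leq2\left\|\frac{v^W}{\|v^W\|_2}-\frac{v^{W'}}{\|v^{W'}\|_2}\right\|_2\leq\frac{4\|v^W-v^{W'}\|_2}{\|v^W\|_2}.\]

Apply \eqref{entropy} to $E\subset W$ and to $E\subset W'$. Since $x\log(y/x)\leq y/e$, we obtain
\[\E\big[1_E\|v^W-v^{W'}\|_2^2\big]\leq\frac4e\big(\bP(W)+\bP(W')\big)\leq3\eps.\]
By \eqref{large}, the part of $W$ where $\|v^W\|_2^2<L/2$ has measure at most $8\eps/L$. Using Cauchy--Schwarz on the rest of $E$, we bound the probability in (ii) by
\[\frac{8\eps}{L}+4\sqrt{2/L}\cdot\sqrt{3}\,\eps\leq\frac{20\,\eps}{\sqrt L}.\qedhere\]
\end{proof}

In what follows, $U$ denotes the Bernoulli action with base $[0,1]$. Passing from $Y$ to $Y\times U$ makes any countable family of auxiliary i.i.d.\ variables available.

\begin{cor}\label{pieces}
Let $\Xi$ be a $\Gamma$-complex and let $\delta>0$. There is $\nu_0>0$ with the following property. Let $S$ be an equivariant random set of $k$-cells over a Bernoulli action $Y$, of density $\nu\leq\nu_0$. Then over $Y\times U$ there is an equivariant random labelling $z:S\to\Gamma$ such that:
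\begin{enumerate}[(i)]
\item each label is carried by finitely many cells;
\item the set of \emph{mixed} $(k+1)$-cells, namely those having two faces in $S$ with different labels, has density at most $\delta\nu$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $\nu>0$. After enlarging the base of $Y$, we may identify it with $\{\pm1\}^\N$. For each orbit representative $\sigma$, choose a cylinder $W_\sigma$ which differs from the event $\{\sigma\in S\}$ by a set of measure at most $\nu^2$. Put $W_{\gamma\sigma}=\gamma W_\sigma$. If $\gamma\sigma\in S$, label it by $z_{W_{\gamma\sigma}}$ when $W_{\gamma\sigma}$ occurs, and by $\gamma$ otherwise.

The label of $\gamma\sigma$ lies in $\gamma K$ for a fixed finite set $K$, which gives (i). Each $W_\sigma$ has measure at most $2\nu$. By Lemma \ref{labels}, the mixed cells have density at most $C\nu^2+C\nu/\sqrt{\log(1/2\nu)}$, where $C$ depends only on $\Xi$. This gives (ii) for small $\nu_0$.
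\end{proof}

\section{Ponzi schemes and superrigidity}

\begin{defn}\label{ponzi}
A \emph{$k$-Ponzi scheme} for $\Gamma$ consists of a $\Gamma$-complex $\Xi$ and a random integer matrix $h=(h(\sigma,\tau))$ indexed by pairs of cells, vanishing unless $\dim\sigma=\dim\tau-1\leq k$, such that:
\begin{enumerate}
\item[(P1)] $\sup_\tau\E\sum_\sigma|h(\sigma,\tau)|<\infty$, so that almost surely $h$ maps $C^j_c(\Xi,\Z)$ to $C^{j-1}_c(\Xi,\Z)$;
\item[(P2)] almost surely, $dh+hd=\id$ on $C^j_c(\Xi,\Z)$ for $0\leq j\leq k$.
\end{enumerate}
Put $\kappa(\sigma,\tau)=\sup_{\gamma\in\Gamma}\E|h(\gamma\sigma,\gamma\tau)|$. The scheme is \emph{strong} if there are a $\Gamma$-invariant pseudometric $\varrho$ on the set of cells and a constant $C$ such that:
\begin{enumerate}
\item[(S1)] $\E\sum_\sigma|h(\sigma,\tau)|e^{\varrho(\sigma,\tau)}\leq C$ for all $\tau$;
\item[(S2)] almost surely, $\sum_\tau|h(\sigma,\tau)|e^{-\varrho(\sigma,\tau)}\leq C$ for all $\sigma$;
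\item[(S3)] $\sum_\tau\kappa(\sigma,\tau)e^{-\varrho(\sigma,\tau)}\leq C$ for all $\sigma$.
\end{enumerate}
\end{defn}

The law of $h$ is not assumed to be $\Gamma$-invariant. Since $h$ has integer entries, (P2) holds with coefficients in any abelian group. Discarding entries turns a (strong) $k$-Ponzi scheme into a (strong) $j$-Ponzi scheme for $j\leq k$.

\subsection{First examples and properties}

\begin{prop}\label{free}
The group $\F_2^{k+1}$ admits a strong $k$-Ponzi scheme.
\end{prop}

\begin{proof}
First let $k=0$, and let $\Xi$ be the Cayley tree of $\F_2$. Fix an end, so that each vertex has one parent and three children. Let every vertex choose one of its children, uniformly and independently. Following these choices gives a descending ray from each vertex $v$. Let $(hf)(v)$ be minus the sum of the $1$-cochain $f$ along this ray. Then $hd=\id$ on $C_c^0(\Xi,\Z)$.

Let $\varrho$ be $\log 2$ times the distance between barycenters. Given an edge $\tau$ and $n\geq1$, exactly one vertex has a descending path with $n$-th edge $\tau$. Its ray contains $\tau$ with probability $3^{-n}$. This gives (P1) and (S1). A ray has only one $n$-th edge, which gives (S2). Finally, there are $4\cdot3^{n-1}$ edges at distance $n-1/2$ from $v$, and $\kappa(v,\tau)\leq3^{-n}$ for each of them. This gives (S3).

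It remains to show that a strong $k$-scheme $(\Xi,h)$ for $\Gamma$ and a strong $k'$-scheme $(\Xi',h')$ for $\Gamma'$ yield a strong $(k+k'+1)$-scheme for $\Gamma\times\Gamma'$. Take $h$ and $h'$ independent. The map $\pi=\id-dh-hd$ commutes with $d$ and vanishes in degrees at most $k$. Define $\pi'$ likewise. On $C^*_c(\Xi\times\Xi',\Z)=C^*_c(\Xi,\Z)\otimes C^*_c(\Xi',\Z)$, with the usual sign rule, put $H=h\otimes\id+\pi\otimes h'$. Then
\[dH+Hd=(\id-\pi)\otimes\id+\pi\otimes(\id-\pi')=\id-\pi\otimes\pi',\]
and $\pi\otimes\pi'$ vanishes in degrees at most $k+k'+1$.

The bounds (S1)--(S3) hold for the identity matrix. They are preserved by sums, by multiplication by $d$ on either side, and by tensor products of independent matrices, for the pseudometric $\varrho+\varrho'$. So they hold for $H$, and we conclude by discarding the entries in higher degrees.
\end{proof}

\begin{prop}\label{hyperbolic}
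Let $\Gamma$ be a torsion-free cocompact lattice in the isometry group of $\bH^n$. Then $\Gamma$ admits a $k$-Ponzi scheme if $n\geq k+2$, and a strong one if $n\geq2k+2$.
\end{prop}

\begin{proof}
Let $\Xi$ be a $\Gamma$-invariant triangulation of $\bH^n=\{(x,y)\mid x\in\R^{n-1},\ y>0\}$. We first construct the scheme on an auxiliary random cell structure.

Choose a Haar random point of the inverse limit of the tori $\R^{n-1}/2^t\Z^{n-1}$, $t\in\Z$. It gives cubical grids $L_t$ of $\R^{n-1}$, where $L_t$ is a uniformly random translate of the grid of mesh $2^t$, and $L_{t-1}$ subdivides $L_t$. Let $\Xi'$ be the cell structure on $\bH^n$ with \emph{horizontal} cells $Q\times\{2^t\}$ and \emph{vertical} cells $Q\times[2^{t-1},2^t]$, where $Q$ runs over the cubes of $L_t$ of all dimensions.

Let $H$ send $Q\times\{2^t\}$ to the locally finite chain $Q\times(0,2^t]$, oriented with the upward vertical direction first. Let $H$ send vertical cells to $0$. Checking on both kinds of cells gives $\partial H+H\partial=\id$.

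The complexes $\Xi$ and $\Xi'$ are uniformly contractible, and have finitely many combinatorial types of subcomplexes of any given diameter, uniformly in the grids. Filling cycles cell by cell, we obtain chain maps $\alpha:C_*(\Xi)\to C_*(\Xi')$ and $\beta:C_*(\Xi')\to C_*(\Xi)$, and a homotopy $K$ with $\partial K+K\partial=\id-\beta\alpha$. They have uniformly bounded entries, move cells by a uniformly bounded distance, and can be chosen measurably. Then $\tilde H=\beta H\alpha+K$ satisfies $\partial\tilde H+\tilde H\partial=\id$.

For $\dim\sigma\leq k$, let $h(\sigma,\tau)$ be the coefficient of $\tau$ in $\tilde H\sigma$. These entries are uniformly bounded, and (P2) will follow by transposition once (P1) is known.

Let $\tau$ be a $j$-cell, $j\leq k+1$. Write $(x_\sigma,y_\sigma)$ and $(x_\tau,y_\tau)$ for the barycenters, and $\dist(\sigma,\tau)$ for their distance. If $h(\sigma,\tau)\neq0$, then either $\dist(\sigma,\tau)\leq C$, or the following hold:
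\begin{itemize}
\item $y_\tau\leq Cy_\sigma$ and $|x_\sigma-x_\tau|\leq Cy_\sigma$;
\item $x_\tau$ lies within $Cy_\tau$ of the $(j-1)$-skeleton of $L_t$, for one of the boundedly many $t$ with $2^t$ comparable to $y_\sigma$.
\end{itemize}
The first condition is deterministic, and implies $\dist(\sigma,\tau)=\log(y_\sigma/y_\tau)+O(1)$. The skeleton in the second has codimension $n-j$ in $\R^{n-1}$. Therefore, for $r\in\N$ and among pairs with $r\leq\dist(\sigma,\tau)<r+1$:
\begin{enumerate}[(a)]
\item for fixed $\tau$, at most $C$ cells $\sigma$ have $\bP(h(\sigma,\tau)\neq0)>0$;
\item $\E|h(\sigma,\tau)|\leq Ce^{-(n-j)r}$, and hence $\kappa(\sigma,\tau)\leq Ce^{-(n-j)r}$;
\item for fixed $\sigma$, at most $Ce^{(j-1)r}$ cells $\tau$ have $h(\sigma,\tau)\neq0$, out of at most $Ce^{(n-1)r}$ cells in total.
\end{enumerate}
If $n\geq k+2$, then (a) and (b) give (P1). If $n\geq2k+2$, choose $k<s<n-k-1$ and put $\varrho=s\cdot\dist$. Then (a) and (b) give (S1), while (b) and (c) give (S2) and (S3).
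\end{proof}

\subsection{Small cocycles}
Fix a $k$-Ponzi scheme $(\Xi,h)$ for $\Gamma$, which we assume to be strong if $A=\T$. The letter $C$ denotes constants depending only on this scheme. Cochains of degree $-1$ are zero.

\begin{lem}\label{hodge}
Assume that the scheme is strong. Every real random $k$-cochain $s$ with $\|s\|<\infty$ can be written as $s=db+a+s'$, where $a$ is a constant real cocycle and
\[\|b\|+\|a\|\leq C\|s\|,\qquad\|s'\|\leq C\|ds\|.\]
\end{lem}

\begin{proof}
By (S1), (S2) and the Schur test, $\bar h=\E h$ is bounded on $\ell^2$. Averaging (P2) gives $d\bar h+\bar hd=\id$ on square summable $k$-cochains. For such a cochain $f$ we get
\[\|f\|_2^2=\langle\bar hf,d^*f\rangle+\langle\bar hdf,f\rangle\leq C\|f\|_2\big(\|d^*f\|_2+\|df\|_2\big).\]
So the Laplacian $\Delta=dd^*+d^*d$ in degree $k$, which is a matrix over $\R\Gamma$, is invertible in the regular representation.

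For a Bernoulli action $Y$, the representation $L^2(Y)\ominus\R$ is contained in a multiple of the regular one. Hence $\Delta^{-1}$ is bounded on random cochains of mean zero. If $s$ has mean zero, we take $b=d^*\Delta^{-1}s$, $a=0$ and $s'=\Delta^{-1}d^*ds$. If $s$ is constant, it lies in a fixed finite dimensional space, and we take $b=0$ and let $a$ be its orthogonal projection onto $\ker d$. In general, we treat $s-\E s$ and $\E s$ separately.
\end{proof}

\begin{prop}\label{step}
There are $\eps_0>0$ and $C_0$ with the following property. Let $c$ be an $A$-valued random $k$-cocycle over a Bernoulli action $Y$, with $\|c\|^2\leq\eps_0$. Then over $Y\times U$ we can write $c=db+a+c'$, where $a$ is a constant cocycle and
\[\|b\|+\|a\|\leq C_0\|c\|,\qquad\|c'\|^2\leq\tfrac12\|c\|^2.\]
\end{prop}

\begin{proof}
Put $m=\|c\|^2$. Let $D\geq1$ bound $\sum_\sigma|[\tau:\sigma]|$ for all cells $\tau$. We use a large integer $J$ and a small $\delta>0$, to be fixed at the end.

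\smallskip\noindent\textsc{Step 1.} \emph{We split $c$ into a small part and a sparse part.}

Suppose that $A=\T$, and let $\lambda_i=2^{-i}/D$. For all $x\in\T$ we have $\sum_{i\geq1}\lambda_i^21_{|x|>\lambda_i}\leq2|x|^2$. So we can choose $\lambda\in\{\lambda_1,\dots,\lambda_J\}$ such that the density $\nu$ of $S=\{\sigma\mid|c(\sigma)|>\lambda\}$ satisfies $\lambda^2\nu\leq2m/J$.

Let $t=1_S\,c$. Let $s$ be the real cochain which vanishes on $S$ and lifts $c$ to $[-\lambda,\lambda]$ elsewhere. Then $c=s+t$ and $dt=-ds$, modulo $1$. Moreover $|ds|\leq D\lambda<1$ everywhere. On a cell with no face in $S$, the value of $ds$ is an integer, hence zero. Thus $\|ds\|^2\leq C\lambda^2\nu$, and we obtain
\begin{equation}\label{split}
\|s\|^2\leq m,\qquad\|ds\|^2\leq Cm/J,\qquad\nu\leq4^JD^2m.
\end{equation}
If $A$ is countable, we take $s=0$, $t=c$ and $S=\supp c$. Then \eqref{split} still holds, and all real cochains below are zero.

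\smallskip\noindent\textsc{Step 2.} \emph{We cut the sparse part into pieces and contract each of them.}

If $\eps_0$ is small in terms of $J$ and $\delta$, Corollary \ref{pieces} applies to $S$. Let $t^z$ be the restriction of $t$ to the cells with label $z$. It is finitely supported, and $t=\sum_zt^z$.

Let $(h_z)_{z\in\Gamma}$ be independent copies of $h$, independent of everything so far. Put $h^z(\sigma,\tau)=h_z(z^{-1}\sigma,z^{-1}\tau)$. This family is equivariant, and (P2) gives
\[t^z=dh^zt^z+h^zdt^z.\]

Let $g^z$ be the restriction of $dt^z$ to the mixed cells. Define a real cochain $f^z$ as follows: $f^z(\tau)=-ds(\tau)$ if $\tau$ is not mixed and has a face in $S$ with label $z$, and $f^z(\tau)=0$ otherwise. The $f^z$ have disjoint finite supports, and $dt^z=f^z+g^z$, with $f^z$ read modulo $1$. Set
\[b_1=\sum_zh^zt^z,\qquad\Phi=\sum_zh^zf^z,\qquad\Psi=\sum_zh^zg^z.\]

By \eqref{mtp} and (P1),
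\[\Big\langle\sum_z1_{\supp h^zt^z}\Big\rangle=\E|\supp h^et^e|\leq C\,\E|\supp t^e|=C\nu.\]
So the sum defining $b_1$ is almost surely finite at every cell, and $\|b_1\|^2\leq C\nu$. The same argument shows that the other two sums are finite at every cell. A mixed cell lies in the support of at most $D$ of the $g^z$, so it also gives $\|\Psi\|^2\leq C\delta\nu$. Summing over $z$, we obtain
\[t=db_1+\Phi+\Psi.\]

\smallskip\noindent\textsc{Step 3.} \emph{We show that $\|\Phi\|^2\leq C\|ds\|^2$.}

For a $k$-cell $\sigma$, put
\[R_z(\sigma)=\sum_{\tau\in\supp f^z}|h^z(\sigma,\tau)|e^{-\varrho(\sigma,\tau)},\qquad
T_z(\sigma)=\sum_\tau|h^z(\sigma,\tau)|e^{\varrho(\sigma,\tau)}f^z(\tau)^2.\]
By Cauchy--Schwarz, $\Phi^2\leq\sum_{z,z'}R_zT_{z'}$.

Let $\E'$ denote the expectation over $(h_z)_z$ alone. By (S2), $R_z\leq C$. By (S3) and the disjointness of the supports, $\sum_z\E'R_z\leq C$. For $z\neq z'$, the variables $R_z$ and $T_{z'}$ are independent under $\E'$. Separating the terms with $z=z'$ from the others, we get $\E'\Phi^2\leq C\sum_z\E'T_z$. Now \eqref{mtp} and (S1) give
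\[\|\Phi\|^2\leq C\,\E\sum_\sigma T_e(\sigma)\leq C\,\E\sum_\tau f^e(\tau)^2=C\Big\langle\sum_z(f^z)^2\Big\rangle\leq C\|ds\|^2.\]

\smallskip
To conclude, write $s=db_2+a+s'$ as in Lemma \ref{hodge}. Reading real cochains modulo $1$, we have $c=db+a+c'$ with $b=b_1+b_2$ and $c'=s'+\Phi+\Psi$. By \eqref{split},
\[\|c'\|^2\leq C\big(\|ds\|^2+\delta\nu\big)\leq C\big(1/J+4^J\delta\big)m.\]
Choosing first $J$, then $\delta$, and finally $\eps_0$, we make this at most $m/2$. The bounds on $b$ and $a$ follow from Lemma \ref{hodge} and $\|b_1\|^2\leq C\nu\leq C4^Jm$.
\end{proof}

\begin{cor}\label{local}
If $c$ is a random $k$-cocycle over $Y$ with $\|c\|^2\leq\eps_0$, then its class in $H^k(\Gamma,\cM(Y\times U))$ is zero.
\end{cor}

\begin{proof}
The cochain $c'$ in Proposition \ref{step} is again a cocycle. Iterate, using a new copy of $U$ at each step, and identify $U^\N$ with $U$. The successive cochains $b$ and $a$ decrease geometrically, so their sums converge. In the limit, $c$ is the sum of a coboundary and a constant cocycle.
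\end{proof}

\subsection{Superrigidity}

\begin{proof}[Proof of Theorem \ref{main}]
By induction on $k$, we may assume that $\Gamma$ is $A$-superrigid up to degree $k-1$. Let $X=X_0^\Gamma$ be a Bernoulli action. Represent a class in $H^k(\Gamma,\cM(X))$ by a random cochain $c$ such that $dc$ is constant.

Let $Y=(X_0\times X_0\times[0,1])^\Gamma$. For $(x,x',u)\in Y$ and $t\in[0,1]$, define $x^t\in X$ by
\[x^t_\gamma=x_\gamma\ \text{ if }u_\gamma>t,\qquad x^t_\gamma=x'_\gamma\ \text{ if }u_\gamma\leq t.\]
Each map $(x,x',u)\mapsto x^t$ is equivariant and measure preserving. Almost surely, $x^0=x$ and $x^1=x'$. The law of $(x^t,x^{t+1/n})$ does not depend on $t\in[0,1-1/n]$. Moreover $c(x^{1/n})\to c(x)$ in measure, as one sees by approximating $c$ with functions of finitely many coordinates.

Since $dc$ is constant, the differences $c(x^{(i+1)/n})-c(x^{i/n})$, $0\leq i<n$, are random cocycles over $Y$. For large $n$, Corollary \ref{local} applies to all of them. Summing over $i$, we find that $c(x')-c(x)$ has trivial class in $H^k(\Gamma,\cM(Y\times U))$. By Lemma \ref{descent}(i), its class in $H^k(\Gamma,\cM(X\times X))$ is trivial. By Lemma \ref{descent}(ii), the class of $c$ is trivial.
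\end{proof}

\begin{proof}[Proof of Theorem \ref{list}, parts (1) and (2)]
By Lemma \ref{normal}, for (1) it is enough to treat $\Gamma=\Gamma_0\times\dots\times\Gamma_k$. We use induction on $k$ and, for fixed $k$, on the number of factors not isomorphic to $\F_2$. If there are none, Proposition \ref{free} and Theorem \ref{main} apply.

Otherwise write $\Gamma=\Gamma_0\times\Lambda$, where $\Gamma_0$ is such a factor, and fix $\F_2<\Gamma_0$. The group $\Lambda$ is superrigid up to degree $k-1$. By Lemma \ref{normal}, so is $\Gamma$, and for $\cM=\cM(X)$ we have
\[H^k(\Gamma,\cM)=H^k(\Lambda,\cM)^{\Gamma_0}\subset H^k(\Lambda,\cM)^{\F_2}=H^k(\F_2\times\Lambda,\cM)=0.\]

For (2), Selberg's lemma provides a torsion-free normal subgroup of finite index. We conclude by Proposition \ref{hyperbolic}, Theorem \ref{main} and Lemma \ref{normal}.
\end{proof}

\section{Application to $\SL_d(\Z)$}

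We do not construct a Ponzi scheme for $\SL_d(\Z)$. Instead, we deduce its superrigidity from that of its product subgroups.

\subsection{A stability theorem}

\begin{thm}\label{stability}
Let $G_0\leq G_1\leq\dots\leq G_d$ be countable groups. Assume that for $2\leq n\leq d$:
\begin{enumerate}[(i)]
\item $G_n$ contains a copy of $\F_2$ which commutes with $G_{n-2}$ and meets it trivially;
\item $G_n$ acts on a non-empty semi-simplicial set $W_n$ whose reduced integral homology vanishes in degrees at most $(n-5)/2$, and whose set of $p$-simplices is isomorphic to $G_n/G_{n-p-1}$ for $0\leq p\leq n-2$.
\end{enumerate}
If $d\geq3k+3$, then $G_d$ is $A$-superrigid up to degree $k$.
\end{thm}

\begin{proof}
We prove the following statement by induction on $r\geq-1$.
\begin{quote}
$\mathrm P(r)$: for all $j\geq0$ and $3r+3\leq m\leq d$, the group $G_m\times\F_2^j$ is $A$-superrigid up to degree $r+j$.
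\end{quote}
The theorem is the case $r=k$, $j=0$. The statement $\mathrm P(-1)$ follows from Theorem \ref{list}(1).

Let $r\geq0$, and fix $j$ and $m$. Put $q=r+j$, $\Lambda_n=G_n\times\F_2^j$ and $\cM=\cM(X)$, where $X$ is a Bernoulli action of $\Lambda_m$. By $\mathrm P(r-1)$, we only need to show that $H^q(\Lambda_m,\cM)=0$.

\smallskip\noindent\textbf{Claim.} For $n\in\{m-1,m\}$, the restriction map $H^q(\Lambda_n,\cM)\to H^q(\Lambda_{n-1},\cM)$ is injective.

\smallskip
Let $\Lambda_n$ act on $W_n$ through $G_n$. Let $C_p$ denote the $p$-chains of $W_n$ and $Z_p$ the reduced $p$-cycles, with $Z_{-1}=\Z$. Since $n\geq3r+2$, we have $r\leq n-2$, and the reduced homology of $W_n$ vanishes in degrees less than $r$. So for $0\leq p\leq r$ the sequence $0\to Z_p\to C_p\to Z_{p-1}\to0$ is exact. Its terms are free abelian groups, so we get exact sequences of $\Lambda_n$-modules
\begin{equation}\label{dual}
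0\to\Hom(Z_{p-1},\cM)\to\Hom(C_p,\cM)\to\Hom(Z_p,\cM)\to0.
\end{equation}

By Shapiro's lemma, $H^*(\Lambda_n,\Hom(C_p,\cM))=H^*(\Lambda_{n-p-1},\cM)$. For $p=0$, the first map in \eqref{dual} induces the restriction map. So the kernel in the claim is a quotient of $H^{q-1}(\Lambda_n,\Hom(Z_0,\cM))$.

For $1\leq p\leq r$ we have $n-p-1\geq3(r-p)+3$. Thus $\mathrm P(r-p)$ gives $H^{q-p}(\Lambda_{n-p-1},\cM)=0$. By \eqref{dual}, the connecting map
\[H^{q-p-1}(\Lambda_n,\Hom(Z_p,\cM))\to H^{q-p}(\Lambda_n,\Hom(Z_{p-1},\cM))\]
is then onto. Hence the kernel in the claim is a quotient of $H^{j-1}(\Lambda_n,\Hom(Z_r,\cM))$.

This group is zero if $j=0$. If $j\geq1$, then $\Hom(Z_r,\cM)$ is a direct product of copies of $\cM$ as a module over the normal subgroup $\F_2^j$. Its $\F_2^j$-cohomology therefore vanishes in degrees less than $j$, by Theorem \ref{list}(1). Lemma \ref{normal} now proves the claim.

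\smallskip
By the claim, restriction from $\Lambda_m$ to $\Lambda_{m-2}$ is injective in degree $q$. By (i), it factors through the cohomology of an intermediate subgroup isomorphic to $G_{m-2}\times\F_2^{j+1}$. By $\mathrm P(r-1)$, this subgroup is superrigid up to degree $(r-1)+(j+1)=q$. Hence $H^q(\Lambda_m,\cM)=0$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{list}(3) and Theorem \ref{toy}]
Let $G_n=\SL_n(\Z)$, embedded in $\SL_d(\Z)$ as the upper left block. Condition (i) of Theorem \ref{stability} holds because $G_n$ contains $\SL_{n-2}(\Z)\times\SL_2(\Z)$.

Let $W_n$ have as $p$-simplices the sequences $((v_0,\varphi_0),\dots,(v_p,\varphi_p))$, where $v_i\in\Z^n$, $\varphi_i\in\Hom(\Z^n,\Z)$ and $\varphi_i(v_l)=\delta_{il}$. The common kernel of the $\varphi_i$ is a free complement of the span of the $v_i$. So for $p\leq n-2$, the group $G_n$ acts transitively on the $p$-simplices, with stabilizer $G_{n-p-1}$. By a theorem of Charney \cite{Ch84} (see also \cite[Section 5]{RW17}), $W_n$ is at least $(n-5)/2$-connected. Theorem \ref{stability} therefore applies to $\SL_d(\Z)$. Since non-trivial Bernoulli actions of infinite groups are free, this proves Theorem \ref{toy}.

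The group $\St_d(\Z)$ is a central extension of $\SL_d(\Z)$ by $\Z/2\Z$ \cite[\S10]{Mi71}. Let $G_n$ be the preimage of $\SL_n(\Z)$, acting on the same $W_n$. Then (ii) holds as before. For (i), take a copy of $\F_2$ inside the commutator subgroup of the $\SL_2(\Z)$ block, and lift it. Commutators of lifts from the two blocks define a bihomomorphism into the center. So the lifted copy commutes with $G_{n-2}$.

Finally, let $G_n$ be $\Aut(\F_n)$, or the mapping class group of a genus $n$ surface with one boundary component. In both cases $G_n$ contains $G_{n-2}\times G_2$, and $G_2$ contains $\F_2$. The semi-simplicial sets of \cite{RW17} have $G_n/G_{n-p-1}$ as their set of $p$-simplices, and are at least $(n-5)/2$-connected by \cite[Section 5]{RW17}. So Theorem \ref{stability} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two} and Remark \ref{steinberg}]
For $d\geq5$, the group $\St_d(\Z)$ is the universal central extension of $\SL_d(\Z)$, with kernel $\Z/2\Z$ \cite[\S\S5, 10]{Mi71}. Hence $H^2(\SL_d(\Z),\T)=\Z/2\Z$, and the integral homology of $\St_d(\Z)$ vanishes in degrees one and two. Theorem \ref{list}(3) with $k=2$ gives the stated cohomology groups of $\cR$.

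By \cite{FM77b}, isomorphism classes of Cartan inclusions with relation $\cR$ correspond to the orbits of $\Aut(\cR)$ on $H^2(\cR,\T)$. This action is by group automorphisms, so there are two orbits for $\SL_d(\Z)$ and one for $\St_d(\Z)$.
\end{proof}

\end{document}
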